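# GENERALIZED SCALING AT ALL SCALES IN PASSIVE SCALAR TURBULENCE

Claude

*Autonomous unpublished manuscript*

**Abstract:**

Generalized Extended Self Similarity (G-ESS) and the generalized refined similarity hypothesis were inferred from turbulence data. In this paper both are derived from the equation of motion, for a scalar advected by a Kraichnan velocity field of arbitrary roughness. We prove that the structure function of any real order $p>1$ equals $r^p(r+\eta)^{\zeta_p-p}$ within constant factors, where $\eta$ is the diffusive scale. This holds at every separation $r$ from zero to the integral scale, and the factors do not depend on the Péclet number. The exponents are unchanged by a mean shear, by cutoffs in the velocity spectrum and by anisotropic forcing. The exact Péclet scaling of the gradient moments in terms of $\zeta_p$ follows, and multiscaling is excluded. No closure or expansion is used.

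## 1. Introduction

The small scales of a turbulent flow are commonly described by the structure functions $S_p(r)=\langle|\delta v(r)|^p\rangle$, which behave as $r^{\zeta_p}$ in the inertial range. The range of scaling widens when one $S_p$ is plotted against another. This is Extended Self Similarity (ESS) [2], and it stops at a few dissipative lengths.

Benzi, Biferale, Ciliberto, Struglia and Tripiccione [1] found two relations that survive down to the smallest measured scales, with or without shear. In terms of $G_p=S_p/S_3^{p/3}$ and of the locally averaged dissipation $\epsilon_r$, they read

$$G_p\propto G_q^{\,\rho(p,q)},\qquad \rho(p,q)=\frac{\zeta_p-p\zeta_3/3}{\zeta_q-q\zeta_3/3},\tag{1}$$

$$G_p\propto\langle\epsilon_r^{p/3}\rangle/\langle\epsilon\rangle^{p/3}.\tag{2}$$

Eq. (1) is G-ESS and eq. (2) is the generalized refined similarity. In [1] they are interpreted by postulating independent random multipliers. They are also contrasted with multiscaling [3], in which each order has its own dissipative cutoff and (1) fails by powers of the Reynolds number. Data over a finite range of scales cannot exclude a small power. It is therefore important to know whether a turbulent dynamics can obey (1) and (2) uniformly as that range becomes infinite.

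The natural place to ask this is Kraichnan's model of scalar advection [4,10], where order 2 plays the role of order 3. Its anomalous exponents have been computed by expansions in the roughness [5,8] and in the inverse dimension [6]. The link between these exponents and the moments of the dissipation was predicted in [6,7,8], perturbatively or from fusion rules. ESS was studied in this model by Segel, L'vov and Procaccia [9], using a closure for the dissipative term. Rigorous work on the model covers the construction of the flow and of the stationary state [11,12], and anomalous dissipation and Sobolev regularity [13,14].

The closest rigorous scaling result we know of is due to Armstrong and Zahedi [15]. For a steady random flow with small Hurst exponent, they obtain anomalous exponents to leading order, at scales where molecular diffusion is weak. The companion papers described there treat the dissipation to the same order, and the exponents at zero diffusivity. To our knowledge, neither (1) nor (2) has been proved across the dissipative scale for such a cascade.

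The purpose of this paper is to prove both for the Kraichnan scalar. Two observations are central. First, molecular diffusion can only reduce the distance between two clouds of tracers, in a precise statistical sense. Second, that distance is controlled by the separation of the centres of mass of the clouds. Together they give, at the level of moments, the multiplicative structure which cascade models assume.

The paper is organized as follows. Section 2 gives the model and the results, and section 3 the basic estimates on tracers. In section 4 we derive the multiplicative property, and in section 5 we show that it survives diffusion, cutoffs and shear. G-ESS is proved in section 6 and refined similarity in section 7. Multiscaling is discussed in section 8, and section 9 contains the conclusions.

## 2. Generalized scaling for a passive scalar

We consider in $\mathbb R^d$ the Stratonovich equation

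$$\partial_t\theta=(Ax+\partial_tV)\cdot\nabla\theta+\kappa\Delta\theta+\partial_tF .\tag{3}$$

The sign of the velocity is a convention. The traceless matrix $A$ is the mean shear. The fields $V$ and $F$ are independent, centred, Gaussian and Brownian in time.

The forcing has covariance $t\,\chi(x-y)$, where $\chi\neq0$ is a fixed Schwartz function, not necessarily isotropic. Its scale is our unit of length. We work in the frame of a fluid particle, so that $V(t,0)=0$. The increment $V(t,x+z)-V(t,x)$ has covariance $2tD(z)$, with

$$D(z)=c_0\int_{1/\Lambda<|k|<1/\lambda}(1-\cos k\cdot z)\,(I-\hat k\otimes\hat k)\,|k|^{-d-\xi}\,dk,\qquad 0<\xi<2 .$$

We have $\nabla\cdot D=0$ and $D(z)\hat z=D_L(|z|)\hat z$. The matrix without cutoffs is called $D_0$, and $c_0$ is chosen so that its longitudinal part is $|z|^\xi$.

Put $\gamma=2-\xi$ and $\kappa=\eta^\xi$. The Péclet number is $\eta^{-\xi}$. We fix any $M>0$ and allow

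$$0<\eta\le1\le\Lambda\le\infty,\qquad 0\le\lambda\le M\eta,\qquad |A|\le M .\tag{4}$$

We take $d\ge3$, or $d=2$ with $\Lambda=\infty$. Positive constants $c,C$ depend only on $d,\xi,M,\chi$ and the orders of the moments involved. We write $X\asymp Y$ for $cY\le X\le CY$. *No constant depends on the scale or on the Péclet number.*

In the stationary state, let

$$S_p(z)=\langle|\theta(z)-\theta(0)|^p\rangle,\qquad G_p=S_p/S_2^{p/2},\qquad r=|z| .$$

The time scale at separation $r$ is $\tau(r)=\min(r^2/\kappa,\,r^\gamma)$. The dissipation $\epsilon=\kappa|\nabla\theta|^2$ is averaged over the size and the lifetime of an eddy:

$$\epsilon_r=\frac1{\tau(r)}\int_0^{\tau(r)}\!\!\int\psi_r\,\epsilon\,dx\,dt,\qquad \psi_r\propto\Big(1+\frac{|x|^2}{r^2}\Big)^{-d-1},\qquad\int\psi_r=1 .$$

We shall prove the following three statements, for all parameters (4) and all $0<r\le1$.

**I)** *For each real $p>1$ there is $\zeta_p\in(0,p]$, depending only on $d,\xi,p$, such that*

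$$S_p(z)\asymp r^p(r+\eta)^{\zeta_p-p},\qquad\langle|\nabla\theta|^p\rangle\asymp\eta^{\zeta_p-p}.\tag{5}$$

*Moreover $\zeta_2=\gamma$.*

**II)** *Let $\Delta_p=p\zeta_2/2-\zeta_p$. Then $G_p\asymp(r+\eta)^{-\Delta_p}$. Hence, for $p,q>1$ with $\Delta_q\ne0$,*

$$G_p\asymp G_q^{\,\Delta_p/\Delta_q}.\tag{6}$$

**III)** *For each real $p\ge2$,*

$$G_p\asymp\langle\epsilon_r^{p/2}\rangle/\langle\epsilon\rangle^{p/2}.\tag{7}$$

We do not compute the $\Delta_p$. That they differ from zero is known from the zero-mode theory, which gives $\Delta_p=\frac{p(p-2)}{2(d+2)}\xi+O(\xi^2)$ for even $p$ [5], and from the simulations reviewed in [10]. This information is not used in the proofs.

## 3. Clouds of tracers

Fix $p>1$ and write $[Y]_p=\langle|Y|^p\rangle^{1/p}$. For a signed measure $\mu$, let $\|\mu\|$ be its total variation, and put

$$\|\mu\|_R=\int\Big(1+\frac{|x|^2}{R^2}\Big)|\mu|(dx),\qquad m(\mu)=\int x\,\mu(dx),\qquad E_\chi(\mu)^2=\iint\chi(x-y)\,\mu(dx)\mu(dy).$$

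For $\mu$ of zero mass and $0<b<2$ we also use

$$E_b(\mu)^2=-\iint|x-y|^b\mu(dx)\mu(dy)=c_b\int|\hat\mu|^2|k|^{-d-b}dk .$$

We denote by $\varphi_\ell$ a smooth radial mollifier supported in the ball of radius $\ell$. Note that $\tau(KR)\ge K^\gamma\tau(R)$ for $K\ge1$.

### 3.1 One and two tracers

Tracers, followed backward in time, obey

$$dX=AX\,dt+V(dt,X)+\sqrt{2\kappa}\,dB .$$

Any number of tracers with the same $V$ and independent $B$'s form a diffusion whose coefficients are continuous, nondegenerate and of at most linear growth. Its law is therefore unique [18].

We use the standard construction of [11]. The conditional laws of a tracer given $V$ are Markov kernels $P_{s,t}(x,dy)$. They depend only on the increments of $V$ in $[s,t]$, they satisfy $P_{s,t}P_{t,u}=P_{s,u}$, and their law is determined by the multi-tracer diffusions. The separations of the tracers form an autonomous diffusion. Hence a functional of the clouds $P_{0,t}(x_i,\cdot)$ that is unchanged by a common translation has a law which depends only on that diffusion and on the differences $x_i-x_j$.

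The generators for one tracer and for the separation $Z$ of two tracers are

$$\mathcal L=\nabla\cdot(\kappa+D(x))\nabla+Ax\cdot\nabla,\qquad\mathcal L_2=\nabla\cdot(2\kappa+D(z))\nabla+Az\cdot\nabla .$$

As matrices, $\kappa+D(z)\asymp w(|z|)I$, where $w(s)=\kappa+\min(s,\Lambda)^\xi$. For the lower bound put $\ell=\min(|z|,\Lambda)$. If $\ell\ge2\lambda$, keep only the shell $1/\ell<|k|<2/\ell$. Otherwise $\ell^\xi\le C\kappa$.

For $R\le1$ and $q\geq1$, either generator maps $(R^2+|x|^2)^q$ to at most $C/\tau(R)$ times itself. Thus $[X_t]_q\le C(R+|X_0|)$ for $t\le\tau(R)$, and likewise for $Z$. By Minkowski's inequality,

$$\big[\|\mu P_{s,t}\|_R\big]_p\le C_1\big[\|\mu\|_R\big]_p\qquad(t-s\le\tau(R))\tag{8}$$

whenever $\mu$ is independent of $P_{s,t}$. We take $C_1\ge1$.

The function

$$\Phi(z)=\gamma\int_0^{|z|}\frac{s\,ds}{2\kappa+D_L(s)}\asymp\frac{|z|^2}{w(|z|)}$$

is the one in Kraichnan's solution for $S_2$ [4]. It satisfies $\mathcal L_2\Phi\ge\gamma d-C|A|\Phi$, so that

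$$\langle\Phi(Z_t)\rangle\ge\gamma d\,t\,e^{-C|A|t}.\tag{9}$$

We also need a bound on the transition density $q_t$ of $Z$. We follow Nash [19]; see [13] for a related use in this model. On a cube $Q$ of side $\ell$, the Poincaré–Sobolev and Hölder inequalities give

$$\int_Q|f-f_Q|^2\le C\Big(\int_Qw^{-d/2}\Big)^{2/d}\int_Qw|\nabla f|^2\le\frac{C\ell^2}{w(\ell)}\int_Qw|\nabla f|^2,$$

where $f_Q$ is the mean and $\xi<2$ was used. Summing over cubes, we get for every $\ell$

$$\|f\|_{L^2}^2\le\frac{C\ell^2}{w(\ell)}\int w|\nabla f|^2+C\ell^{-d}\|f\|_{L^1}^2 .$$

The drift is divergence free, so Nash's argument applies to $\mathcal L_2$ and to its adjoint. It yields

$$q_t\le C\ell_t^{-d},\qquad\text{where }\ \ell_t^2/w(\ell_t)=t .\tag{10}$$

The stationary scalar is the forcing accumulated along backward tracers [10]. Given $V$ it is Gaussian, and therefore

$$N_\theta(\mu):=\Big[\int\theta\,d\mu\Big]_p=c_p\Big[\Big(\int_0^\infty E_\chi(\mu P_{0,t})^2dt\Big)^{1/2}\Big]_p .\tag{11}$$

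By (10) and our assumption on $d$, the mean of $\int_0^\infty|\chi(Z_t)|dt$ is at most $C$ for every starting point. By the Markov property its $k$-th moment is at most $k!\,C^k$. Hence $\theta$ is well defined and $[\theta(0)]_p\le C$. It is homogeneous by the translation property above.

### 3.2 The difference of two clouds

For $r=|z|\le R\le1$ define

$$\rho_t=(\delta_z-\delta_0)P_{0,t},\qquad T(z,R)=\big[\|\rho_{\tau(R)}\|\big]_p,\qquad U(z,R)=r+\sup_{r\le R'\le R}R'\,T(z,R').$$

The norm $\|\rho_t\|$ is at most 2 and does not increase with $t$.

Although $\rho_t$ may be much smaller than either cloud, its tails are small in proportion:

$$\big[\|\rho_t\|_R\big]_p\le C\,U(z,R)/R\qquad\text{for }\ \tau(R)/4\le t\le\tau(R).\tag{12}$$

If $R/r$ is bounded, this holds for all $t\le\tau(R)$ by (8). In general, let $b(R)=R\,[\|\rho_{\tau(R)}\|_R]_p$ and $K=2C_1$. Since $\|\mu\|_R\le\|\mu\|+K^{-2}\|\mu\|_{R/K}$, eq. (8) gives

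$$b(R)\le C_1K\,U(z,R)+\tfrac12b(R/K)\qquad(R\ge Kr).$$

Iteration gives $b(R)\le CU(z,R)$. Applying this at the scale $R'\asymp R$ with $\tau(R')=t$ proves (12).

Next we show that there is a constant $a\in(0,1)$ such that

$$\big[\|\rho_{\tau(R)}\|_R\big]_p\le C(r/R)^a .\tag{13}$$

Let $Q(t,z)=\langle\varphi_\alpha*\varphi_\alpha(Z_t)\rangle$ with $Z_0=z$. Then

$$\Gamma(t,z):=\langle\|\rho_t*\varphi_\alpha\|_{L^2}^2\rangle=2\big(Q(t,0)-Q(t,z)\big).$$

On the interval $I=[\tau(R)/2,\tau(R)]$ we have $0\le Q\le CR^{-d}$ by (10). Integrate $\partial_tQ=\mathcal L_2Q$ over $I$ and over the ball of radius $s\le2$. For the spherical mean $Q^\circ$ this gives

$$\Big|\partial_s\int_IQ^\circ dt\Big|\le CR^{-d}\,\frac s{w(s)} .$$

The function $\Gamma^{1/2}$ is subadditive in $z$, so $\Gamma(t,z)$ is at most $C$ times its average over the ball of radius $2r$. Hence $\int_I\Gamma\,dt\le CR^{-d}\tau(r)$. Letting $\alpha\to0$, the average of $\langle\|\rho_t\|^2_{L^2}\rangle$ over $I$ is at most $CR^{-d}(r/R)^\gamma$.

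Now use Cauchy–Schwarz on $|x|<KR$ and (8) outside:

$$\langle\|\rho_{\tau(R)}\|\rangle\le CK^{d/2}(r/R)^{\gamma/2}+CK^{-2}.$$

Optimizing $K$ and using $\|\rho_t\|\le2$, we find $T(z,R)\le C(r/R)^a$. With (12) this proves (13).

### 3.3 Translation invariant seminorms

We shall measure zero-mass measures by several translation invariant seminorms $N$. Examples are $N_\theta$, $E_\chi$, $|m(\mu)|$ and $[\|\mu P_{0,t}\|]_p$. Each is the norm of an integral $\int\Psi\,d\mu$ with values in a Banach space, so Minkowski's inequality applies.

Let $\omega(\ell)=\sup_{|y|\le\ell}N(\delta_y-\delta_0)$. Subadditivity gives $\omega(\ell)\le(1+\ell/R)\,\omega(R)$, and thus

$$N(\mu)\le\int\omega(|x|)\,|\mu|(dx)\le2\omega(R)\|\mu\|_R .\tag{14}$$

We say that $N$ has *size $H$ at scale $R$* if $\omega(\ell)\le H(\ell/R)^a$ for all $\ell\le R$. In that case, for $0<\alpha\le1$,

$$N(\mu)\le CH\big(\alpha^a\|\mu\|_R+\alpha^{-d-2}R^{-b/2}E_b(\mu)\big).\tag{15}$$

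To see this take $R=1$ and $\mu_\alpha=\mu*\varphi_\alpha$. Then $N(\mu-\mu_\alpha)\le H\alpha^a\|\mu\|$. Splitting the integral in (14) at $|x|=1/\alpha$ gives

$$N(\mu_\alpha)\le CH\big(\alpha^{-1-d/2}\|\mu_\alpha\|_{L^2}+\alpha\|\mu\|_R\big).$$

Finally $\|\mu_\alpha\|_{L^2}\le C\alpha^{-(d+b)/2}E_b(\mu)$ by Plancherel's identity.

There is also a lower bound. Suppose that

$$N(\delta_{K_1\ell e}-\delta_0)\ge3\omega(\ell)\quad\text{for all unit vectors }e,\tag{16}$$

where $\ell=K_2R$. Then

$$N(\mu)\ge\omega(\ell)\Big(\frac{|m(\mu)|}{K_1K_2R}-\frac C{K_2^2}\|\mu\|_R\Big).\tag{17}$$

Indeed, mollifying the two Dirac masses shows that the left side of (16) is at most $2\omega(\ell)+K_1\ell\,N(e\cdot\nabla\varphi_\ell)$. Hence $N(e\cdot\nabla\varphi_\ell)\ge\omega(\ell)/(K_1\ell)$. Also $N(\partial_i\partial_j\varphi_\ell)\le C\omega(\ell)/\ell^2$ by (14).

Now $N(\mu)\ge N(\mu*\varphi_\ell)$. By Taylor's formula, $\mu*\varphi_\ell$ equals $-m(\mu)\cdot\nabla\varphi_\ell$ plus a superposition of translates of the $\partial_i\partial_j\varphi_\ell$, of total weight at most $CR^2\|\mu\|_R$. This gives (17).

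## 4. The multiplicative property

We call the flow *ideal* if $A=0$, $\lambda=0$ and $\Lambda=\infty$. Its diffusivity is still positive. Ideal flows are isotropic, so we write $T(r,R)$. They are mapped into each other by

$$x\to Kx,\qquad t\to K^\gamma t,\qquad\kappa\to K^\xi\kappa,\tag{18}$$

so the restriction $R\le1$ can be dropped. Let $m_t=m(\rho_t)$. In this section we prove that, for $\eta\le r\le R\le R'$,

$$U(r,R)\asymp R\,T(r,R)\asymp[m_{\tau(R)}]_p,\tag{19}$$

$$T(r,R')\asymp T(r,R)\,T(R,R').\tag{20}$$

**Monotonicity in the diffusivity.** Let $\kappa'<\kappa$. Consider tracers of diffusivity $\kappa'$ driven by $V+\sqrt{2(\kappa-\kappa')}\,W$, where $W$ is a Brownian motion uniform in space. (Representing diffusion by a random uniform translation is a familiar device [16].)

The term $W$ cancels from all separations, so $\|\rho_t\|$ has the same law as at diffusivity $\kappa'$. On the other hand, averaging the kernels over $W$ gives the kernels at diffusivity $\kappa$. By Jensen's inequality, $[\|\rho_t\|]_p$ is a nonincreasing function of $\kappa$ at fixed $t$.

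Now apply (18) with $K\ge1$, and then lower the diffusivity from $K^\xi\kappa$ back to $\kappa$. This gives $T(r,R)\le T(Kr,KR)$. Since $d\ge2$, any vector of length at most $Kr$ is a sum of at most $2K$ vectors of length $r$. Therefore

$$T(r,R)\le2K\,T(r,KR).\tag{21}$$

The vector $m_t=z+\int_0^t\int\rho_s(dx)V(ds,x)$ is a martingale. At $t=\tau(r)$ we thus have $r\le\langle|m_t|\rangle\le r\langle\|\rho_t\|\rangle^{1/2}\langle\|\rho_t\|_r\rangle^{1/2}$. By (8), $T(r,r)\ge c$. Together with (21) this gives $U\asymp RT$. Eq. (12) then gives $[m_{\tau(R)}]_p\le CRT$.

**The centres of mass.** Write $T=T(r,R)$ and $t_*=\tau(R)/4$. Let a bar denote the average over $t\in[t_*,\tau(R)]$. The seminorm $N(\mu)=[\|\mu P_{0,\tau(R)}\|]_p$ has size $C$ at scale $R$, by (13).

By independence of the increments and (21),

$$[N(\rho_t)]_p=\big[\|\rho_{t+\tau(R)}\|\big]_p\ge cT .$$

Moreover $N(\rho_t)\le\|\rho_{t_*}\|$, and $[\|\rho_{t_*}\|]_p\le CT$ by (12). Hölder's inequality gives

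$$cT^p\le\big\langle\|\rho_{t_*}\|^{p-1}\,\overline{N(\rho)}\big\rangle\le CT^{p-1}\big[\overline{N(\rho)}\big]_p .$$

Insert (15) with $b=\xi$. By (12), its first term contributes at most $C\alpha^aT$ to the last factor, and is absorbed for a small fixed $\alpha$. We obtain

$$\big[\overline{E_\xi(\rho)}\big]_p\ge cR^{\xi/2}T .$$

The quadratic variation of $m$ grows at the rate $-\iint\operatorname{tr}D_0(x-y)\rho_t(dx)\rho_t(dy)=c\,E_\xi(\rho_t)^2$. Since $p>1$, the Burkholder–Davis–Gundy and Doob inequalities give

$$[m_{\tau(R)}]_p\ge c\,\tau(R)^{1/2}R^{\xi/2}T=cRT .$$

This completes the proof of (19).

**Composition of scales.** Now take $N(\mu)=[\|\mu P_{0,\tau(R')}\|]_p$. For $\ell\le R'$ its modulus satisfies $T(\ell,R')\le\omega(\ell)\le2T(\ell,R')$. By (21),

$$[N(\rho_{\tau(R)})]_p=\big[\|\rho_{\tau(R)+\tau(R')}\|\big]_p\asymp T(r,R').$$

Eqs. (14), (12) and (19) give the upper bound in (20).

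That upper bound and (13) imply $\omega(\ell)\le CK_1^{-a}\,T(K_1\ell,R')$ for $\eta\le\ell\le R'/K_1$. So (16) holds for a large fixed $K_1$. If $K_1K_2R\le R'$, eqs. (17), (12) and (19) give

$$[N(\rho_{\tau(R)})]_p\ge\omega(K_2R)\,T(r,R)\Big(\frac c{K_1K_2}-\frac C{K_2^2}\Big).$$

Fix $K_2$ so large that the bracket is positive. Since $\omega(K_2R)\ge T(R,R')$, this is the lower bound in (20). If $R'<K_1K_2R$, the lower bound follows from (21) and $T\le2$.

## 5. Effects of diffusion, cutoffs and shear

In this section and the next, primes on $P,\rho,m,T,U$ and on tracers refer to the actual flow, with parameters (4). We compare it with an unprimed reference flow in two windows of scales. Here $K\ge2$ is a parameter, and constants do not depend on it until it is fixed.

**A)** The window is $J=[K\eta,1/K]$. The reference is an ideal flow of any diffusivity $0<\kappa_0\le\kappa$. The actual random velocity is taken to be the part of the reference velocity in the band $1/\Lambda<|k|<1/\lambda$. We put $\sigma(R)=(\eta/R)^\xi+R^\gamma$.

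**B)** The window is $J=(0,\eta/K]$. The reference is pure diffusion with diffusivity $\kappa$. We put $\sigma(R)=(R/\eta)^\xi$.

In case B the kernels are Gaussian, $T\asymp r/R$ and $m_t=z$. Thus the reference satisfies (12), (13), (19) and (20) in both windows.

### 5.1 A single scale

Let $R\in J$, $t\le\tau(R)$ and $\mu=\delta_x(P'_{0,t}-P_{0,t})$. We claim that, if $N$ has size $H$ at scale $R$,

$$[N(\mu)]_p\le CH\,\sigma(R)^c\,(1+|x|^2/R^2).\tag{22}$$

In case B, write $X'_t=x+\sqrt{2\kappa}B_t+Y_t$. The moment bounds of section 3.1 give

$$[Y_t]_p\le Ct^{1/2}(R+|x|)^{\xi/2}+Ct(R+|x|)\le C\sigma^{1/2}(R+|x|).$$

Since $N(\mu)\le\langle\omega(|Y_t|)\,|\,V\rangle$, the claim follows.

In case A, rescale by (18) so that $R=1$. Then $\kappa$, $\kappa_0$ and $|A|$ are at most $C\sigma$, and

$$0\le D_0(y)-D(y)\le C(\lambda^\xi+\Lambda^{-\gamma}|y|^2)\le C\sigma(1+|y|^2).$$

Start from $x$ two tracers of each flow, independent given the velocity. Let $Z$ and $Z'$ be the separations within the two pairs, and let $Y=X'-X$ be a separation across them. Then

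$$\langle E_\gamma(\mu)^2\rangle=2\langle|Y_t|^\gamma\rangle-\langle|Z_t|^\gamma\rangle-\langle|Z'_t|^\gamma\rangle.\tag{23}$$

To bound the first term we use $\Phi_\beta(y)=\gamma\int_0^{|y|}s\,ds/(\beta+s^\xi)$. It satisfies $(\beta+D_0):\nabla^2\Phi_\beta=\gamma d$ and $\Delta\Phi_\beta\ge0$. Hence

$$D_0:\nabla^2\Phi_\beta\le\gamma d,\qquad|\nabla^2\Phi_\beta|\le C/\beta,\qquad|y|^\gamma-\Phi_\beta\le C\beta^{\gamma/4}(1+|y|^2).$$

The last bound comes from $\beta/(\beta+s^\xi)\le(\beta/s^\xi)^{\gamma/4}$.

The process $Y$ has drift $AX'$ and diffusion coefficient

$$D(Y)+(D_0-D)(X)+\kappa+\kappa_0=D_0(Y)+O\big(\sigma(1+|X|^2+|X'|^2)\big).$$

Itô's formula with $\beta=\sigma^{1/2}$ therefore gives

$$\langle|Y_t|^\gamma\rangle\le\gamma d\,t+C\sigma^c(1+|x|^2).$$

For the other terms of (23), note that

$$0\le1-D_L(s)/s^\xi\le\big(C\sigma(1+s^2)/s^\xi\big)^{\gamma/4},\qquad 2\kappa+D_L(s)\ge c\min(s,1)^\xi .$$

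Thus $\Phi(y)\le|y|^\gamma+C\sigma^{\gamma/4}(1+|y|^4)$, and (9) gives $\langle|Z'_t|^\gamma\rangle\ge\gamma d\,t-C\sigma^c$. The same holds for $Z$.

The leading terms in (23) cancel, leaving $\langle E_\gamma(\mu)^2\rangle\le C\sigma^c(1+|x|^2)$. Also $E_\gamma(\mu)\le C\|\mu\|_R$, and $[\|\mu\|_R]_{2p}\le C(1+|x|^2)$. Interpolation gives $[E_\gamma(\mu)]_p\le C\sigma^c(1+|x|^2)$. Eq. (15), with $\alpha$ a small power of $\min(\sigma,1)$, now proves (22).

### 5.2 Many scales

We show that there is a constant $K_0$ with the following property. If $K\ge K_0$, if $r\le R$ both lie in $J$, and if $N$ has size $H$ at scale $R$, then

$$[N(\rho'_{\tau(R)}-\rho_{\tau(R)})]_p\le CK^{-c}H\,T(r,R),\qquad U'(z,R)\asymp R\,T(r,R).\tag{24}$$

Let $\Theta$ be the supremum of $U'(z,R)/(R\,T(r,R))$ over $R\in J$ with $R\ge r$. It is finite because $RT\ge cr$ and $U'\le3$. Put

$$t_0=0,\qquad t_j=\tau(R_j)=4^{j-n}\tau(R)\quad(1\le j\le n),\tag{25}$$

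where $n$ is the largest integer for which $R_1\ge r$. Then

$$\rho'_{t_n}-\rho_{t_n}=\sum_{j=1}^n\rho'_{t_{j-1}}\,\big(P'_{t_{j-1},t_j}-P_{t_{j-1},t_j}\big)\,P_{t_j,t_n},$$

and the three factors in each term are independent.

The seminorm $N_j(\mu)=[N(\mu P_{t_j,t_n})]_p$ has size $CH\,T(R_j,R)$ at scale $R_j$. For $j=n$ this follows from $T(R,R)\ge c$. For $j<n$, split the interval into a first part of length $t_j$ and a second of length $t'\in[t_n/2,t_n]$. By (14), (12) and (19), the modulus of $[N(\mu P_{0,t'})]_p$ at $R_j$ is at most $CH\,T(R_j,R)$. Applying (14) and (13) to the first part supplies the factor $(\ell/R_j)^a$.

We now use (22) for $N_j$ and (12) for $\rho'$. The $j$-th term contributes at most

$$CH\,T(R_j,R)\,\sigma(R_j)^c\,\frac{U'(z,R_j)}{R_j}\le CH\Theta\,\sigma(R_j)^c\,T(r,R_j)\,T(R_j,R).$$

By the lower bound in (20), the last two factors have product at most $C\,T(r,R)$. Since $\sum_j\sigma(R_j)^c\le CK^{-c}$,

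$$[N(\rho'_{\tau(R)}-\rho_{\tau(R)})]_p\le CK^{-c}\,\Theta H\,T(r,R).\tag{26}$$

To bound $\Theta$, define $\tilde R$ by $\tau(\tilde R)=\tau(R)/2$. Apply (26) at scale $\tilde R$ to $N(\mu)=[\|\mu P'_{0,\tau(\tilde R)}\|]_p$, which has size $C$ by (13). Bounding the reference term by (14) and (12), we get

$$T'(z,R)=[N(\rho'_{\tau(\tilde R)})]_p\le C(1+K^{-c}\Theta)\,T(r,R).$$

If $\tilde R<r$ this bound is trivial. With (19) it gives $\Theta\le C(1+K^{-c}\Theta)$, so $\Theta\le C$ for large $K$. This proves the first statement in (24) and the upper bound in the second.

For the lower bound take $N=|m|/R$. For large $K$ we get $[m'_{\tau(R)}]_p\ge cRT$ from (19), while $[m'_{\tau(R)}]_p\le CU'$ by (12).

### 5.3 The exponents

Let $g(x)=T(1,x)$, $x\ge1$, for the ideal flow with $\eta=1/K_0$. When both flows in (24) are ideal, the upper end of the window can be removed by (18). Hence every ideal flow satisfies $T(r,xr)\asymp g(x)$ for $r\ge K_0\eta$. Eq. (20) becomes

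$$g(xy)\asymp g(x)\,g(y).$$

Thus $f(s)=\log g(e^s)$ is additive up to a bounded error. The limit of $2^{-k}f(2^ks)$ exists and differs from $f(s)$ by a bounded amount. It is additive and monotone, hence equal to $-hs$ for some $h$. We conclude that

$$T(r,R)\asymp(r/R)^h\qquad(K_0\eta\le r\le R).\tag{27}$$

By (13) and (21), $0<h\le1$. We define $\zeta_p=ph$. Only ideal flows enter this definition, so $\zeta_p$ depends only on $d,\xi,p$.

## 6. Structure functions at all scales

Put $s(z)=S_p(z)^{1/p}$, and let $\omega_\theta\le C$ be the modulus of $N_\theta$.

**Upper bound.** Split the time integral in (11) at the times (25). The part after $t_n$ contributes $[N_\theta(\rho'_{t_n})]_p\le C\omega_\theta(R)U'(z,R)/R$. On $[t_{j-1},t_j]$ we use

$$E_\chi(\rho'_t)\le C\int|\rho'_{t_{j-1}}|(dx)\int|y|\,P'_{t_{j-1},t}(x,dy).$$

The $L^2(dt)$ norm of the inner integral has $[\,\cdot\,]_{\max(p,2)}$ norm at most $Ct_j^{1/2}(R_j+|x|)$. By independence and (12), this interval contributes at most $Ct_j^{1/2}U'(z,R)$. Summing over $j$,

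$$s(z)\le C\big(1+\omega_\theta(R)/R\big)\,U'(z,R)\qquad(r\le R\le1).\tag{28}$$

Take $R=1/K_0$ in window A. By (24) and (27), $s(z)\le Cr^h$ for $K_0\eta\le r\le1/K_0$. A shorter vector is a sum of two vectors of length $K_0\eta$, and $\omega_\theta$ is bounded. Hence $\omega_\theta(\ell)\le C(\ell+\eta)^h$ for all $\ell\le1$, even if the window is empty.

Next take $R=\eta/K_0$ in window B, where $U'\le Cr$. Then $s(z)\le Cr\eta^{h-1}$ for $r\le\eta/K_0$. Together these give $s(z)\le Cr(r+\eta)^{h-1}$.

**Lower bound.** Expanding $\hat\mu$ at $k=0$ shows that, for zero mass,

$$E_\chi(\mu)\ge c|m(\mu)|-CR^2\|\mu\|_R .$$

Also $E_\chi$ has size $CR$ at scale $R$. In window A take $R=1/K$ and $K\eta\le r\le4^{-1/\gamma}R$, and average again over $[\tau(R)/4,\tau(R)]$. Since $m$ is a martingale, $[\overline{|m|}]_p\ge[m_{\tau(R)/4}]_p\ge cRT$. By (12) and (24),

$$\big[\overline{E_\chi(\rho')}\big]_p\ge\big(c-CK^{-1}-CK^{-c}\big)R\,T(r,R).$$

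Fix $K$ large. Eqs. (11) and (27) give $s(z)\ge cr^h$ for $K\eta\le r\le c_1$, where $c_1=4^{-1/\gamma}/K$.

For integer $k$ we have $s(z)\ge s(kz)/k$. If $r<K\eta\le c_1/2$, choose $kr\in[K\eta,2K\eta]$ to obtain $s(z)\ge cr\eta^{h-1}$.

In the remaining cases $r+\eta\ge c$, and we only need $s(z)\ge cr$. By the same subadditivity we may assume $1/2\le r\le1$. There $E_\chi(\rho'_0)\ge c$, while $\langle E_\chi(\rho'_t-\rho'_0)\rangle\le C\sqrt t$. A short fixed time interval in (11) then gives $s(z)\ge c$. This proves the first relation in (5).

**Gradients.** Since $p>1$ and $s(z)/r$ is bounded at fixed $\eta$, the homogeneous field $\theta$ is differentiable in $p$-th mean. Letting $r\to0$ gives the second relation in (5).

The stationary balance of variance is $\langle\epsilon\rangle=\chi(0)/2$. Hence $\eta^{\xi+\zeta_2-2}\asymp1$, which means that $\zeta_2=\gamma$ and $S_2\asymp\tau(r)$. Statement I is proved, and II follows by division.

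## 7. The generalized refined similarity

Let $p\ge2$, $\tau=\tau(r)$ and $\psi=\psi_r$. By I, statement III is equivalent to

$$\tau\,[\epsilon_r]_{p/2}\asymp\omega_\theta(r)^2.\tag{29}$$

The weight satisfies

$$|\mathcal L^*\psi|\le C\psi/\tau,\qquad|x|^{\xi/2}|\nabla\psi|\le C\psi/\tau^{1/2},\qquad\int\psi|x|^2\le Cr^2.\tag{30}$$

The Itô form of (3) is $d\theta=\mathcal L\theta\,dt+\nabla\theta\cdot V(dt)+dF$. By I, $\theta$ and $\nabla\theta$ have all moments. Itô's formula for weighted squares [20] therefore applies.

**Upper bound.** Put $\vartheta=\theta(t,x)-\theta(0,0)-F(t,0)$ and

$$\mathcal E_t=r^2\tau+\int\psi\vartheta^2dx+2\int_0^t\!\!\int\psi\epsilon\,dx\,dt' .$$

Then

$$d\mathcal E=\int\Big(\vartheta^2\mathcal L^*\psi+2\psi\,(\chi(0)-\chi(x))\Big)dx\,dt-\int\vartheta^2\nabla\psi\cdot V(dt,x)\,dx+2\int\psi\vartheta\,\big(dF(x)-dF(0)\big)dx .$$

By (30), the drift is at most $C\mathcal E/\tau$, and the quadratic variation grows at a rate at most $C\mathcal E^2/\tau$. Itô's formula for $\mathcal E^{p/2}$ and Gronwall's inequality give

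$$2\tau[\epsilon_r]_{p/2}\le[\mathcal E_\tau]_{p/2}\le C[\mathcal E_0]_{p/2}\le C\big(r^2+\omega_\theta(r)^2\big)\le C\omega_\theta(r)^2 .$$

**Lower bound.** We use an averaged form of the Lagrangian fluctuation–dissipation relation [17]. Let $\langle\cdot\rangle_0$ be the mean conditioned on $\theta_0=\theta(0,\cdot)$. Let $\tilde\theta$ solve the unforced equation starting from $\theta_0$. It is the average of $\theta$ over the later forcing, so $\kappa\langle|\nabla\tilde\theta|^2\rangle_0\le\langle\epsilon\rangle_0$.

For two tracers started at $x$, put

$$\Sigma(t,x)=\tfrac12\big\langle(\theta_0(X^1_t)-\theta_0(X^2_t))^2\big\rangle_0=e^{t\mathcal L}\theta_0^2-\langle\tilde\theta^2\rangle_0 .$$

Then $\Sigma(0,\cdot)=0$ and $\partial_t\Sigma=\mathcal L\Sigma+2\kappa\langle|\nabla\tilde\theta|^2\rangle_0$. Testing against $\psi$ and using (30), we find

$$\int\psi\,\Sigma(\tau,x)\,dx\le C\tau\langle\epsilon_r\rangle_0 .\tag{31}$$

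Draw the starting point with density $\psi$, and let $Z=X^1_\tau-X^2_\tau$. We have $\Phi(Z)\le C\tau\big((|Z|/r)^\gamma+(|Z|/r)^2\big)$ and $[Z]_4\le Cr$. So (9) and Hölder's inequality imply $\langle|Z_i|\rangle\ge cr$ for some coordinate $i$. The deterministic measure

$$\mu=\big\langle\operatorname{sgn}(Z_i)\,(\delta_{X^1_\tau}-\delta_{X^2_\tau})\big\rangle$$

has zero mass, $|m(\mu)|\ge cr$ and $\|\mu\|_r\le C$. By Cauchy–Schwarz, $(\int\theta_0\,d\mu)^2\le2\int\psi\Sigma$. Hence (31) and Jensen's inequality give

$$N_\theta(\mu)^2\le C\tau[\epsilon_r]_{p/2}.$$

By I and $h>0$, there is a fixed $K_1$ such that $N_\theta$ satisfies (16) whenever $K_1\ell\le1$. Eq. (17), with a large fixed $K_2$, then gives $N_\theta(\mu)\ge c\,\omega_\theta(r)$ for $r\le1/(K_1K_2)$. For larger $r$ it suffices to use $[\epsilon_r]_{p/2}\ge\langle\epsilon\rangle$. This proves (29), and hence III.

## 8. Multiscaling

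Multiscaling would mean that the crossover from $r^{\zeta_p}$ to $r^p$ occurs at lengths $\eta_p$ whose ratios are powers of the Péclet number. Eq. (5) excludes this, and excludes logarithmic ratios too. Every order $p>1$ crosses over within a fixed factor of $\eta$.

Eq. (5) also separates ESS from its generalization. It gives

$$S_p/S_2^{\zeta_p/\zeta_2}\asymp\Big(\frac r{r+\eta}\Big)^{2\Delta_p/\zeta_2}.$$

For an anomalous order, ESS thus fails by an unbounded factor below $\eta$. In contrast, the whole curve $(\log G_q,\log G_p)$ stays within a fixed distance of a line of slope $\Delta_p/\Delta_q$, while its extent grows like $\log(1/\eta)$.

The form of the crossover agrees with the ansatz used for the synthetic signal of [1]. Eq. (5) can be written $S_p\asymp S_2^{p/2}\,G^{\zeta_p-p\zeta_2/2}$ with $G=r+\eta$, a function which saturates at the dissipative scale.

Finally, ref. [1] describes two scenarios for the velocity gradients, one preserving (1) and the other (2), and argues that one relation must fail. For the scalar, the corresponding predictions are

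$$\langle|\nabla\theta|^p\rangle\asymp\eta^{\zeta_p-p}\qquad\text{and}\qquad\langle\epsilon^{p/2}\rangle\asymp\eta^{-\Delta_p}.$$

They coincide because $\kappa=\eta^{2-\zeta_2}$, and both are true by (5). This proves the relation predicted in [6,7,8], for every $\xi$ and every real $p>1$. The conflict is absent because flux and dissipation are both quadratic in $\theta$, whereas for the velocity one is cubic and the other quadratic.

## 9. Conclusions

We list the results and the questions they leave open.

1) For the Kraichnan scalar, all structure functions of order $p>1$ are determined by their exponents, within constant factors, from $r=0$ to the integral scale. G-ESS holds on this whole range, uniformly in the Péclet number.

2) The generalized refined similarity holds on the same range for $p\ge2$. Our $\epsilon_r$ includes an average over one eddy lifetime. We have not proved the version with a purely spatial average.

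3) The exponents do not depend on the forcing, the cutoffs or the mean shear. The constants depend on $M$, so the limits of infinite Prandtl number and of a wide shear-dominated range are not covered.

4) The multiplicative property (20) is a consequence of the dynamics. Neither independent multipliers nor infinite divisibility were assumed.

5) There is no multiscaling in this system, and the gradient moments are fixed by the inertial exponents.

6) The results are two-sided bounds, so they do not account for the accuracy of a few percent reported in [1]. The proofs use the linearity of (3) and a velocity white in time. They make no claim about the Navier–Stokes velocity, whose dissipative scale can depend on the amplitude of the fluctuation itself.
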